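\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Refl}{\mathsf{R}}

\begin{document}
\title[The edge of Warren's process]{The edge of Warren's process:\\ reflected KPZ fixed points and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take Warren's triangular array of Brownian motions, in which each level is reflected off the previous one. It is determinantal along space-like paths, and there its largest particles are described by the Airy line ensemble. Off such paths an edge scaling limit has been known only for the very largest particle of each level.

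We find the joint limit of the $k$ largest particles, for every $k$, at all levels and times. It is a sequence of KPZ fixed points, driven by independent directed landscapes, each reflected downwards off the previous one. This gives a max-min formula for the Airy line ensemble. The same limit governs the edge of the Borodin--Ferrari growth model in $2+1$ dimensions and of domino shuffling.

The limit is a Markov process which can be started from general ordered profiles. The Airy line ensemble attracts all localised initial data and is the only self-similar law among them.
\end{abstract}
\maketitle

\section{Introduction}

Dyson~\cite{Dy62} found that the eigenvalues of a Hermitian matrix with Brownian entries move like Brownian motions conditioned not to collide. Warren~\cite{Wa07} built the same motion without any matrix. On level $n=1,2,\dots$ he places particles $\lambda^{(n)}_1\geq\dots\geq\lambda^{(n)}_n$, all started at the origin, which satisfy
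\begin{equation}\label{eq:warren}
\lambda^{(n-1)}_k\leq\lambda^{(n)}_k\leq\lambda^{(n-1)}_{k-1},
\qquad
\lambda^{(n)}_k(\tau)=B^{(n)}_k(\tau)+P^{(n),+}_k(\tau)-P^{(n),-}_k(\tau).
\end{equation}
Here $\lambda^{(n-1)}_0=+\infty$, $\lambda^{(n-1)}_n=-\infty$, and the $B^{(n)}_k$ are independent standard Brownian motions. The continuous non-decreasing processes $P^{(n),+}_k$ and $P^{(n),-}_k$ grow only when the first, respectively the second, inequality is an equality. Warren proved that level $n$ is then a Dyson Brownian motion with $n$ particles.

Adler, Nordenstam and van Moerbeke~\cite{ANvM14} showed that this process is determinantal along \emph{space-like paths}, on which the level decreases as time increases. Up to a change of variables its kernel is that of the minors of Dyson's matrix; see also~\cite{FF10}. The exact formulas for two discrete relatives, the growth model of Borodin and Ferrari~\cite{BF14} and the shuffling algorithm for the Aztec diamond~\cite{EKLP92,No10}, have the same restriction. It is a serious one, because fluctuations travel along characteristics, on which level and time increase together~\cite{Fe08}. A space-like path therefore sees only one instant of the limiting evolution. At the edge that instant is the Airy line ensemble~\cite{PS02,CH14}. How does this ensemble move?

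For the top line the answer is known. The particles $\lambda^{(n)}_1$ evolve on their own and are last passage values. They converge to the KPZ fixed point~\cite{MQR21}, driven by the directed landscape of Dauvergne, Ortmann and Vir\'ag~\cite{DOV22}, and multi-time formulas are given in~\cite{JR21,Li22}. Every other line is pushed from both sides and is not a last passage value. As far as we know, no time-like limit has been identified even for the second line.

Let $\LL_1,\LL_2,\dots$ be \emph{independent} directed landscapes, and let $\ell_k(\pi)$ be the length of a path $\pi$ in $\LL_k$. These notions are recalled in Section~\ref{sec:landscape}. Put $h_k(0,0)=0$ and, for $t>0$ and $k\geq2$,
\begin{equation}\label{eq:maxmin}
\begin{aligned}
h_1(y,t)&=\LL_1(0,0;y,t),\\
h_k(y,t)&=\sup_{\pi}\ \inf_{0\leq s\leq t}\bigl[h_{k-1}(\pi(s),s)+\ell_k(\pi|_{[s,t]})\bigr].
\end{aligned}
\end{equation}
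The supremum is over continuous paths of finite length with $\pi(0)=0$ and $\pi(t)=y$. One may picture a traveller who collects weight along $\pi$, and who loses the excess whenever the total rises above the ceiling $h_{k-1}$. The infimum is what remains on arrival.

\begin{theorem}\label{thm:warren}
For Warren's process let
\[
h^N_k(x,t)=N^{-1/3}\Bigl(\lambda^{(\lfloor Nt\rfloor)}_k\bigl(Nt+2xN^{2/3}\bigr)-2Nt-2xN^{2/3}\Bigr).
\]
As $N\to\infty$, the functions $h^N_k$ converge in law to the functions $h_k$, jointly in $k\geq1$ and uniformly on compact subsets of $\R\times(0,\infty)$.
\end{theorem}

The proof is completed in Section~\ref{sec:together}. The landscape $\LL_k$ arises from the Brownian motions $B^{(n)}_k$, $n\geq k$.

Write $\A_1>\A_2>\cdots$ for the parabolic Airy line ensemble, so that the curves $\A_k(x)+x^2$ form the stationary determinantal process with the extended Airy kernel. Already at a single time the theorem says something about it.

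\begin{corollary}\label{cor:airy}
The sequence $(h_k(\cdot,1))_{k\geq1}$ defined by~\eqref{eq:maxmin} is the parabolic Airy line ensemble.
\end{corollary}
\begin{proof}
The $h^N_k(\cdot,1)$ are the rescaled top curves of a Dyson Brownian motion. These converge in law to $(\A_k)_{k\geq1}$; see~\cite{CH14,DOV22}.
\end{proof}

The two discrete models are instances of one recursion. Take i.i.d.\ weights $w_k(i,j)\geq0$ and define, for $k\geq1$ and $i,j\geq0$,
\begin{equation}\label{eq:lattice}
G_k(i,j)=\min\Bigl\{G_{k-1}(i,j),\ w_k(i,j)+\max\bigl(G_k(i-1,j),G_k(i,j-1)\bigr)\Bigr\},
\end{equation}
with $G_0=+\infty$ and $G_k(-1,j)=G_k(i,-1)=0$. For exponential weights this is the Borodin--Ferrari model with packed initial condition: $G_k(i,j)$ is the time at which the $k$th particle from the left on level $i+k$ makes jump number $j+1$. Indeed, the maximum is the time at which that jump becomes possible, the weight is the wait for the particle's clock, and $G_{k-1}(i,j)$ is the time at which it would be pushed. In domino shuffling the clocks are replaced by coin tosses~\cite{No10}. Then $\Prob[w=n]=2^{-n-1}$, and $G_k(i,j)$ counts the steps at which the particle stays put before that jump.

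\begin{theorem}\label{thm:lattice}
Let the weights be exponential or geometric, and let $\rho>0$. There are constants $\mu_1,\mu_2,\sigma,\chi>0$ such that the conclusion of Theorem~\ref{thm:warren} holds for
\[
h^N_k(x,t)=\frac{G_k(i,j)-\mu_1i-\mu_2j}{\chi N^{1/3}},\qquad
i=\lfloor Nt\rfloor,\quad j=\lfloor\rho Nt+\sigma xN^{2/3}\rfloor .
\]
\end{theorem}

The constants are those of the ordinary last passage problem $G_1$. Both theorems follow from Theorem~\ref{thm:general}, which allows general boundary data. It also allows any weight law, provided that one layer converges to the directed landscape and each $G_k$ is tight at one point. The tightness is not needed for continuous boundary data.

We now describe the limit as a dynamics. A \emph{profile} is an upper semicontinuous function $\R\to[-\infty,\infty)$, not identically $-\infty$, which is bounded above by $C(1+|x|)$ for some $C$. \emph{Initial data} are a sequence of profiles $f=(f_1\geq f_2\geq\cdots)$. Put $h^f_0=+\infty$ and
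\begin{equation}\label{eq:general}
h^f_k(y,t)=\sup_\pi\,\min\Bigl\{f_k(\pi(0))+\ell_k(\pi),\ \inf_{0\leq s\leq t}\bigl[h^f_{k-1}(\pi(s),s)+\ell_k(\pi|_{[s,t]})\bigr]\Bigr\},
\end{equation}
where $\pi(t)=y$ and $\pi(0)$ is now free. Thus $h^f_1$ is the KPZ fixed point started from $f_1$. We recover~\eqref{eq:maxmin} when each $f_k$ is the \emph{narrow wedge}, equal to $0$ at the origin and $-\infty$ elsewhere. Functions $u^N$ converge to $u$ \emph{in hypograph} if $\limsup u^N(x_N)\leq u(x)$ whenever $x_N\to x$, and for each $x$ some such sequence has $u^N(x_N)\to u(x)$.

\begin{theorem}\label{thm:process}
Almost surely the following hold for all initial data $f$ and all $k$.
\begin{enumerate}
\item[(i)] The function $h^f_k$ is finite and continuous for $t>0$. It is the largest function $u$ on $\R\times[0,\infty)$ with $u(\cdot,0)\leq f_k$, $u\leq h^f_{k-1}$ and
\begin{equation}\label{eq:sub}
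u(y,t)\leq\sup_x\,[u(x,s)+\LL_k(x,s;y,t)],\qquad 0\leq s<t.
\end{equation}
\item[(ii)] If $t_0>0$ and $h^f_k(y_0,t_0)<h^f_{k-1}(y_0,t_0)$, then $u=h^f_k$ gives equality in~\eqref{eq:sub} for all $y$ close to $y_0$ and all $s<t$ close to $t_0$.
\item[(iii)] Let $f^N$ be initial data with a common bound $C(1+|x|)$ such that $f^N_l\to f_l$ in hypograph for every $l$. Then $h^{f^N}_k\to h^f_k$ uniformly on compact subsets of $\R\times(0,\infty)$.
\end{enumerate}
Furthermore, $t\mapsto(h^f_k(\cdot,t))_{k\geq1}$ is a time-homogeneous Markov process. With $S_bu(x,t)=b^{-1}u(b^2x,b^3t)$, the processes $S_bh^f$ and $h^{S_bf}$ have the same law.
\end{theorem}

This is proved in Section~\ref{sec:limit}, except for (iii), which is proved in Section~\ref{sec:times}. By (ii), the lines are KPZ fixed points with independent noises wherever they do not touch. By Corollary~\ref{cor:airy} and scaling, the lines~\eqref{eq:maxmin} almost surely do not touch at a given time. All the repulsion in the Airy line ensemble is therefore produced on a random set of times of measure zero.

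\begin{theorem}\label{thm:attractor}
Suppose that $f_1(x)/\sqrt{|x|}\to-\infty$ as $|x|\to\infty$. Then $S_bh^f$ converges in law to the process~\eqref{eq:maxmin} as $b\to\infty$, in the sense of Theorem~\ref{thm:warren}.

Let $f$ be random initial data with this decay, independent of the landscapes, and fix $b>1$. Then $b^{-1}h^f(b^2\,\cdot\,,b^3-1)$ has the same law as $f$ if and only if $f$ is the parabolic Airy line ensemble.
\end{theorem}

Unlike the characterisation of Aggarwal and Huang~\cite{AH23}, this one involves no Gibbs property. At the other extreme, over short times, we obtain an explicit time-like law for all the lines together.

\begin{corollary}\label{cor:short}
As $\delta\downarrow0$, the variables $\delta^{-1/3}(h_k(0,1+\delta)-h_k(0,1))$, $k\geq1$, converge in law to independent copies of $\max_x[B(x)+\LL_1(x,0;0,1)]$. Here $B$ is an independent two-sided Brownian motion of variance $2$.
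\end{corollary}

This maximum has the Baik--Rains distribution~\cite{BR00}. The last two results are proved in Section~\ref{sec:times}.

The paper is arranged as follows. Section~\ref{sec:landscape} collects what we use about the directed landscape. Section~\ref{sec:paths} sets up notation in which all three models and their limit are given by one formula. Section~\ref{sec:limit} proves a comparison principle for the limit, and Section~\ref{sec:asymptotics} deduces convergence from it by the method of upper and lower limits familiar from viscosity solutions~\cite{BS91}. Section~\ref{sec:times} treats long and short times.

Two other space-time extensions of the Airy line ensemble should be mentioned. Sodin~\cite{So15} constructed the edge limit of the minors of time-dependent Wigner matrices, in which the level varies only on the scale $N^{2/3}$. Dauvergne and Zhang~\cite{DZ21} constructed the limit of last passage along disjoint paths, which corresponds to RSK dynamics. There all the lines are functions of a single landscape, whereas here each line has its own. We say nothing about the bulk, where an infinite system of symmetrically reflected interlacing Brownian motions was recently constructed in~\cite{CGT26}. A first moment count suggests that the times at which two lines touch have Hausdorff dimension $2/3$. We leave this open.

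\section{The directed landscape}\label{sec:landscape}

Throughout, $p=(x,s)$ and $q=(y,t)$ are points of the plane, and the second coordinate is called time. For $s<t$ put $Q(p,q)=(x-y)^2/(t-s)$. Let $\HH=\R\times[0,\infty)$ and $\HH^\circ=\R\times(0,\infty)$.

The directed landscape is a random continuous function $\LL(p;q)$ on $\R^4_\uparrow=\{s<t\}$. Its law is invariant under translations of the plane and under the scaling $b^{-1}\LL(b^2x,b^3s;b^2y,b^3t)$. Its restrictions to time intervals with disjoint interiors are independent. The \emph{length} of a continuous path $\pi:[s,t]\to\R$ is
\[
\ell(\pi)=\inf_{s=t_0<\dots<t_m=t}\ \sum_{l=1}^m\LL(\pi(t_{l-1}),t_{l-1};\pi(t_l),t_l),
\]
and a one-point path has length $0$. Length is additive under concatenation. By~\cite[Definition 10.1, Corollary 10.7 and Lemma 13.2]{DOV22}, the following hold almost surely.
\begin{enumerate}
\item[(L1)] $\LL(p;q)=\max_z[\LL(p;z,u)+\LL(z,u;q)]$ whenever $s<u<t$.
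\item[(L2)] For each $T$ there is a $C$ such that, for $-T\leq s<t\leq T$ and all $x,y$,
\[
|\LL(p;q)+Q(p,q)|\leq C(t-s)^{1/4}(1+|x|+|y|).
\]
\item[(L3)] Any $p$ and $q$ with $s<t$ are joined by a path of length $\LL(p;q)$.
\end{enumerate}
The published form of (L2) is stronger, with exponent $1/3$ and logarithmic factors. We extend $\LL$ by $\LL(p;p)=0$, and by $\LL(p;q)=-\infty$ if $p\neq q$ and $t\leq s$.

\section{Paths under a ceiling}\label{sec:paths}

\subsection{Definitions}
A \emph{passage system} consists of a set of sites, a family of directed paths through them, and a real weight $w(\pi)$ for each path. Single sites are paths, the family is closed under cutting and concatenation, and $w$ is additive under concatenation. Let $d(p;q)$ be the largest weight of a path from $p$ to $q$, or $-\infty$ if there is no such path. We assume that the largest weight is attained, and call a maximiser a \emph{geodesic}. There are three examples.
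\begin{itemize}
\item In the \emph{landscape system} the sites are the points of $\R^2$, the paths are the graphs of continuous functions of finite length, and $w=\ell$. Then $d=\LL$.
\item In the \emph{Brownian system} the sites are $\Z\times\R$. A path runs to the right along row $i$, collecting the increments of a two-sided Brownian motion attached to that row. It may step from $(i,\tau)$ to $(i+1,\tau)$ with weight zero. The rows are independent.
\item In the \emph{lattice system} the sites are $\Z^2$ and carry i.i.d.\ weights. A path takes steps $(1,0)$ and $(0,1)$ and collects the weights of all its sites but the first.
\end{itemize}

Let $f$ and $g$ be functions on the sites with values in $[-\infty,\infty)$ and $[-\infty,\infty]$ respectively. We call $f$ the \emph{source}. For a path $\pi$ starting at $p$, write $\pi^r$ for its part from the site $r$ onwards, and set
\[
V(\pi)=\min\Bigl\{f(p)+w(\pi),\ \inf_{r\in\pi}[g(r)+w(\pi^r)]\Bigr\},
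\qquad
\Refl(f,g)(q)=\sup_{\pi\text{ ends at }q}V(\pi).
\]
The operator $\Refl$ is increasing in both arguments. It satisfies $\Refl(f,g)\leq g$ and $\Refl(f+c,g+c)=\Refl(f,g)+c$. We regard a profile as a source which is $-\infty$ off the line $t=0$. Then~\eqref{eq:general} reads $h^f_k=\Refl(f_k,h^f_{k-1})$ in the system of $\LL_k$.

If $\pi$ is the concatenation of $\pi'$ and $\gamma$, additivity gives
\begin{equation}\label{eq:split}
V(\pi)=\min\Bigl\{V(\pi')+w(\gamma),\ \inf_{r\in\gamma}[g(r)+w(\gamma^r)]\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $h=\Refl(f,g)$.
\begin{enumerate}
\item[(a)] If $\pi$ passes through $r$ and ends at $q$, then $V(\pi)\leq h(r)+d(r;q)$.
\item[(b)] Let $\gamma$ be a geodesic from $p$ to $q$. If $a\leq h(p)$ and $a+d(p;r)\leq g(r)$ for all $r\in\gamma$, then $h(q)\geq a+d(p;q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cut $\pi$ at $r$ and use~\eqref{eq:split}. In (b) we have $g(r)+w(\gamma^r)\geq a+d(p;q)$ for all $r\in\gamma$. Insert this in~\eqref{eq:split} and take the supremum over all $\pi'$ ending at $p$.
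\end{proof}

\subsection{The three models}
For Warren's process put $G_k(i,\tau)=\lambda^{(i+k)}_k(\tau)$ for $i,\tau\geq0$, and $G_0=+\infty$. Let the $k$th Brownian system have $B^{(i+k)}_k$ on row $i$, extended independently to negative $i$ and $\tau$. For~\eqref{eq:lattice}, let the $k$th lattice system have the weights $w_k$, extended likewise. In both cases the systems are independent for different $k$.

\begin{proposition}\label{prop:exact}
In both cases $G_k=\Refl(F_k,G_{k-1})$ in the $k$th system, on the positive quadrant. The source $F_k$ equals $G_k(0,0)$ at the origin and $-\infty$ elsewhere.
\end{proposition}
\begin{proof}
On the lattice, apply~\eqref{eq:split} with $\gamma$ the last step of the path. This gives the recursion~\eqref{eq:lattice}.

For Warren's process we use a form of the explicit two-sided Skorokhod map~\cite{KLRS07,BKR09}, which we derive directly. By~\eqref{eq:warren}, $X=G_k(i,\cdot)=B+P^+-P^-$ is reflected between $\alpha=G_k(i-1,\cdot)$ and $\beta=G_{k-1}(i,\cdot)$, where $\alpha=-\infty$ if $i=0$. Fix $\tau$ and put, for $0\leq u\leq\tau$,
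\[
\Phi(u,c)=\min\Bigl\{c+B(\tau)-B(u),\ \inf_{u\leq v\leq\tau}[\beta(v)+B(\tau)-B(v)]\Bigr\}.
\]
Given $u$, let $v$ be the last time in $[u,\tau]$ at which $X=\beta$, or $v=u$ if there is none. Then $P^-$ is constant on $[v,\tau]$, so
\[
X(\tau)\geq X(v)+B(\tau)-B(v)\geq\Phi(u,X(u))\geq\Phi(u,\alpha(u)).
\]
Now let $u$ be the last time in $[0,\tau]$ at which $X=\alpha$, or $u=0$ if there is none. Then $P^+$ is constant on $[u,\tau]$, so $X(\tau)\leq X(v)+B(\tau)-B(v)$ for all $v\in[u,\tau]$. Hence $X(\tau)\leq\Phi(u,X(u))$ for this $u$. All particles start at zero, so we have shown that
\[
G_k(0,\tau)=\Phi(0,0),\qquad G_k(i,\tau)=\max_{0\leq u\leq\tau}\Phi\bigl(u,G_k(i-1,u)\bigr)\quad(i\geq1).
\]
By~\eqref{eq:split}, cutting a path where it leaves row $i-1$, the function $\Refl(F_k,G_{k-1})$ obeys the same recursion in $i$.
\end{proof}

\section{The limit process}\label{sec:limit}

In this section $\LL$ is a fixed continuous function satisfying (L1)--(L3), and we work in its landscape system.

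\subsection{Ceilings}
A function $g:\HH\to[-\infty,\infty)$ is a \emph{ceiling} if it is finite and continuous on $\HH^\circ$, and for every compact $K\subset\HH$ there is a $C$ with
\begin{equation}\label{eq:ceiling}
g(q)\geq g(p)-Q(p,q)-C(t-s)^{1/4},\qquad p,q\in K,\ s<t.
\end{equation}
The constant $+\infty$ also counts as a ceiling. For $s<t$ let
\[
\Gamma(p,q)=\{r:\LL(p;r)+\LL(r;q)\geq\LL(p;q)\}.
\]
This set contains every geodesic from $p$ to $q$. The next lemma says that over a short time a geodesic cannot overshoot a ceiling by much.

\begin{lemma}\label{lem:overshoot}
Let $g$ be a ceiling and $K\subset\HH$ compact. There is a $C_K$, depending only on $K$, on $\LL$ and on the constants in~\eqref{eq:ceiling}, such that
\[
g(p)+\LL(p;r)\leq g(r)+C_K(t-s)^{1/4}
\]
for all $p,q\in K$ with $s<t$ and all $r\in\Gamma(p,q)$.
\end{lemma}
\begin{proof}
Let $r=(z,u)\in\Gamma(p,q)$ differ from $p$ and $q$, so that $s<u<t$. Let $(\bar z,u)$ lie on the segment from $p$ to $q$. By (L2),
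\[
(z-\bar z)^2\Bigl(\frac1{u-s}+\frac1{t-u}\Bigr)=Q(p,r)+Q(r,q)-Q(p,q)\leq C(1+|z|).
\]
So all the sets $\Gamma(p,q)$ lie in one compact set $K'$. For $r\neq p$, combine the upper bound (L2) on $\LL(p;r)$ with~\eqref{eq:ceiling} on $K'$. The case $r=p$ is trivial.
\end{proof}

\subsection{A comparison principle}
Fix a ceiling $g$ and a profile $f\leq g(\cdot,0)$. A \emph{subsolution} is a function $u$ on $\HH$ with $u(\cdot,0)\leq f$ and $u\leq g$ which satisfies~\eqref{eq:sub} for $\LL$. A \emph{supersolution} is a function $v$ on $\HH^\circ$ with the following property. For every compact $K\subset\HH$ there is a $C$ such that, for $p,q\in K$ with $s<t$,
\begin{align}
v(q)&\geq f(x)-Ct^{1/4}+\LL(p;q)&&\text{if }s=0,\label{eq:super1}\\
v(q)&\geq\min\{v(p),\,g(p)-C(t-s)^{1/4}\}+\LL(p;q)&&\text{if }s>0.\label{eq:super2}
\end{align}

We compare them through a scheme in which the ceiling acts at finitely many times. Given $t>0$ and $m\geq1$, let $t_l=lt/m$, $u_m(\cdot,0)=f$ and
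\[
u_m(z,t_l)=\min\Bigl\{g(z,t_l),\ \sup_x\,[u_m(x,t_{l-1})+\LL(x,t_{l-1};z,t_l)]\Bigr\},\qquad1\leq l\leq m.
\]
These values are finite by (L1) and (L2).

\begin{lemma}\label{lem:comparison}
If $u$ is a subsolution, $v$ a supersolution and $q=(y,t)\in\HH^\circ$, then
\[
u(q)\leq\liminf_{m\to\infty}u_m(q)\leq\limsup_{m\to\infty}u_m(q)\leq v(q).
\]
\end{lemma}
\begin{proof}
Induction on $l$ gives $u(\cdot,t_l)\leq u_m(\cdot,t_l)$, and so the first inequality.

For the last one, we may pass to a subsequence along which $u_m(q)$ tends to its upper limit and is bounded below. Starting from $p_m=q$, choose points $p_l=(x_l,t_l)$ backwards so that
\begin{equation}\label{eq:chain}
u_m(p_l)\leq u_m(p_{l-1})+\LL(p_{l-1};p_l)+m^{-2}.
\end{equation}
Summing, and using (L1) and (L2), we get for every $l$
\begin{align*}
u_m(q)-1&\leq f(x_0)+\LL(p_0;p_l)+\LL(p_l;q)\\
&\leq C(1+|x_0|+|x_l|)-\frac{(x_0-x_l)^2+(x_l-y)^2}{t}.
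\end{align*}
Hence all the $p_l$ lie in a compact set which does not depend on $m$. Let $C$ be the supersolution constant of this set and $\omega=C(t/m)^{1/4}$. We claim that
\[
v(p_l)\geq u_m(p_l)-\omega-lm^{-2},\qquad 1\leq l\leq m.
\]
For $l=1$ this follows from~\eqref{eq:super1} and~\eqref{eq:chain}. Suppose it holds for some $l<m$. Since $g(p_l)\geq u_m(p_l)$, both $v(p_l)$ and $g(p_l)-\omega$ are at least $u_m(p_l)-\omega-lm^{-2}$. So~\eqref{eq:super2} and~\eqref{eq:chain} give the claim for $l+1$. The error $\omega$ is thus paid only once. Take $l=m$ and let $m\to\infty$.
\end{proof}

\begin{proposition}\label{prop:solution}
The function $h=\Refl(f,g)$ is both a subsolution and a supersolution, and $h(\cdot,0)=f$. It is again a ceiling, with constants in~\eqref{eq:ceiling} that depend only on $\LL$ and on those of $g$.
\end{proposition}
\begin{proof}
Only one-point paths contribute at time $0$, so $h(\cdot,0)=f$. A path from time $0$ to time $t$ visits every time in between, so $h$ is a subsolution by Lemma~\ref{lem:basic}(a).

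By Lemma~\ref{lem:overshoot} we may apply Lemma~\ref{lem:basic}(b) with $a=\min\{h(p),g(p)-C_K(t-s)^{1/4}\}$. This gives the inequality in~\eqref{eq:super2} for all $s\geq0$. As $h\leq g$, it follows that
\begin{equation}\label{eq:almost}
h(q)\geq h(p)+\LL(p;q)-C_K(t-s)^{1/4},\qquad p,q\in K,\ s<t.
\end{equation}
This contains~\eqref{eq:super1}. With (L2) it gives~\eqref{eq:ceiling} for $h$. It also shows that $h$ is locally bounded below on $\HH^\circ$.

It remains to prove continuity. For $s<t\leq T$ and bounded $y$, the growth bound on $f$, \eqref{eq:sub} and (L2) give
\begin{equation}\label{eq:growth}
h(p)\leq C(1+|x|),\qquad h(p)+\LL(p;q)\leq C(1+|x|)-Q(p,q).
\end{equation}
So for $q$ in a compact subset of $\HH^\circ$ the supremum in~\eqref{eq:sub} can be restricted to a fixed interval $|x|\leq M$. By~\eqref{eq:almost},
\[
0\leq\sup_{|x|\leq M}[h(x,s)+\LL(x,s;q)]-h(q)\leq C(t-s)^{1/4}.
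\]
For fixed $s$ the supremum is continuous in $q$ on $t>s$. The oscillation of $h$ at $q$ is therefore at most $C(t-s)^{1/4}$ for every $s<t$, and so it is zero.
\end{proof}

\subsection{The Markov property}
\begin{proof}[Proof of Theorem~\ref{thm:process}, except for (iii)]
Apply Proposition~\ref{prop:solution} inductively, with landscape $\LL_k$, profile $f_k$ and ceiling $g=h^f_{k-1}$. It shows that $h=h^f_k$ is a ceiling, with constants that do not depend on $f$. By Lemma~\ref{lem:comparison} it is the largest subsolution. This proves (i).

For (ii), let $q$ be close to $(y_0,t_0)$ and let $t-s$ be small. By~\eqref{eq:growth} we have $h(p)+\LL(p;q)\leq h(q)$ unless $p$ is also close to $(y_0,t_0)$. In that case $h(p)\leq g(p)-C(t-s)^{1/4}$ by continuity, and~\eqref{eq:super2} gives the same inequality.

Lemma~\ref{lem:comparison} also gives $h(q)=\lim_m u_m(q)$. Hence $h^f_k(\cdot,t)$ is a measurable function of $f$ and of the landscapes up to time $t$. By~\eqref{eq:growth}, the functions $h^f_k(\cdot,s)$ are again initial data. Cut each path at time $s$, use~\eqref{eq:split}, and take the supremum over the first piece. This shows, by induction on $k$, that after time $s$ the process is given by~\eqref{eq:general} started at time $s$ from $h^f(\cdot,s)$. The Markov property and time homogeneity now follow from the independence and translation invariance of the landscapes. The scaling property follows from that of the landscapes.\end{proof}

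\section{Asymptotics}\label{sec:asymptotics}

\subsection{A deterministic stability result}
Let $\LL$ be as in Section~\ref{sec:limit}. Consider a sequence of passage systems with sites in $\R^2$, weights $w^N$ and passage values $d^N$. Points with a subscript $N$ are always sites of the $N$th system. We say that the systems \emph{converge to} $\LL$ if the following hold.
\begin{enumerate}
\item[(C1)] Every point of the plane is a limit of sites. If $p_N\to p$ and $q_N\to q$ with $s<t$, then $d^N(p_N;q_N)\to\LL(p;q)$.
\item[(C2)] Time does not decrease along paths. Every path can be completed to a continuous curve by inserting segments of length at most $\varepsilon_N$, where $\varepsilon_N\to0$.
\end{enumerate}
The first assertion of the next lemma is a form of the hypograph convergence used in~\cite{DV21}.

\begin{lemma}\label{lem:usc}
For all $p_N\to p$ and $q_N\to q$ we have $\limsup d^N(p_N;q_N)\leq\LL(p;q)$.

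Suppose also that $s<t$, and let $\pi_N$ be paths from $p_N$ to $q_N$ with $\liminf w^N(\pi_N)\geq c>-\infty$. Then for large $N$ these paths lie in a fixed bounded set, and every limit point $r$ of sites $r_N\in\pi_N$ satisfies $\LL(p;r)+\LL(r;q)\geq c$.
\end{lemma}
\begin{proof}
In the first assertion only the case $s=t$ needs proof. Take $o_N\to o=(x,s-\eta)$. Concatenation gives $d^N(p_N;q_N)\leq d^N(o_N;q_N)-d^N(o_N;p_N)$, and the right side tends to $\LL(o;q)-\LL(o;p)$. This is $0$ if $p=q$. Otherwise it tends to $-\infty$ as $\eta\downarrow0$, by (L2).

The inequality for $r$ now follows from $w^N(\pi_N)\leq d^N(p_N;r_N)+d^N(r_N;q_N)$. By (L2) it confines $r$ to a bounded set. If the paths were unbounded along a subsequence, then by (C2) they would have limit points on arbitrarily large circles.
\end{proof}

\begin{proposition}\label{prop:stability}
Let the systems converge to $\LL$. Let $g$ be a ceiling, $f\leq g(\cdot,0)$ a profile, and $h=\Refl(f,g)$. Let $h^N=\Refl(f^N,g^N)$ in the $N$th system, where $f^N=-\infty$ off the line $t=0$. Assume the following.
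\begin{enumerate}
\item[(a)] $g^N(q_N)\to g(q)$ whenever $q_N\to q\in\HH^\circ$.
\item[(b)] $\limsup f^N(x_N)\leq f(x)$ whenever $x_N\to x$.
\item[(c)] For every compact $K\subset\HH^\circ$,
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\sup_{|x|\geq M,\ q\in K}[f^N(x)+d^N(x,0;q)]=-\infty.
\]
\item[(d)] If $f(x)>-\infty$ and $\eta>0$, there are a point $p\in\HH^\circ$ within distance $\eta$ of $(x,0)$ and sites $p_N\to p$ with $\liminf h^N(p_N)\geq f(x)-\eta$.
\end{enumerate}
Then $h^N(q_N)\to h(q)$ whenever $q_N\to q\in\HH^\circ$.
\end{proposition}

Condition (d) excludes a loss of height at times too early to be seen in the limit.

\begin{proof}
For $q\in\HH^\circ$ let $\overline h(q)$ and $\underline h(q)$ be the largest and smallest subsequential limits of $h^N(q_N)$ over all sequences $q_N\to q$. Put $\overline h(\cdot,0)=f$. We show that $\overline h$ is a subsolution and $\underline h$ a supersolution. Lemma~\ref{lem:comparison} and Proposition~\ref{prop:solution} then give $\overline h\leq h\leq\underline h$, which is the assertion.

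\emph{The upper limit.} By (a), $\overline h\leq g$. Suppose that $\overline h(q)>-\infty$. Along a subsequence there are paths $\pi_N$ from $(x_N,0)$ to $q_N\to q$ with $V(\pi_N)\to\overline h(q)$. We have $V(\pi_N)\leq f^N(x_N)+w^N(\pi_N)$, so by (c) we may assume that $x_N\to x$. Then (b) and (C1) give
\[
\overline h(q)\leq f(x)+\LL(x,0;q),
\]
which is~\eqref{eq:sub} for $s=0$. By (b) the weights $w^N(\pi_N)$ are bounded below, so the paths stay bounded by Lemma~\ref{lem:usc}. Given $0<s<t$, use (C2) to find, along a further subsequence, sites $r_N\in\pi_N$ converging to a point $r$ with time $s$. Lemma~\ref{lem:basic}(a) gives $\overline h(q)\leq\overline h(r)+\LL(r;q)$, as required.

\emph{The lower limit.} Let $K\subset\HH$ be compact and let $p,q\in K$ with $0<s<t$. We claim that for any one sequence $p_N\to p$,
\begin{equation}\label{eq:lower}
\underline h(q)\geq\min\bigl\{\liminf h^N(p_N),\ g(p)-C_K(t-s)^{1/4}\bigr\}+\LL(p;q).
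\end{equation}
Let $a$ be a real number strictly below the minimum. Take $q_N\to q$ and geodesics $\gamma_N$ from $p_N$ to $q_N$. By Lemma~\ref{lem:usc} these stay bounded and their limit points lie in $\Gamma(p,q)\subset\HH^\circ$. For large $N$ we then have $a+d^N(p_N;r)\leq g^N(r)$ at every $r\in\gamma_N$. Otherwise (a) and Lemma~\ref{lem:usc} would produce an $r\in\Gamma(p,q)$ with $a+\LL(p;r)\geq g(r)$, contradicting Lemma~\ref{lem:overshoot}. So Lemma~\ref{lem:basic}(b) gives $h^N(q_N)\geq a+d^N(p_N;q_N)$ for large $N$. This proves~\eqref{eq:lower}, and with it~\eqref{eq:super2}.

For~\eqref{eq:super1}, let $(x,0)\in K$ with $f(x)>-\infty$, and take $p$ and $p_N$ from (d) with $\eta<\min(1,t)$. Since $h^N\leq g^N$, we have $g(p)\geq f(x)-\eta$. Apply~\eqref{eq:lower} on the closed unit neighbourhood of $K$ in $\HH$. This gives
\[
\underline h(q)\geq f(x)-\eta-Ct^{1/4}+\LL(p;q),
\]
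with $C$ independent of $\eta$, $x$ and $q$. Let $\eta\downarrow0$ and use the continuity of $\LL$.
\end{proof}

\subsection{General weights and boundary data}
Take independent copies, indexed by $k$, of the Brownian system or of a lattice system. Given constants $\rho,\mu_1,\mu_2,\sigma,\chi$, place the site $(i,j)$ at the point
\[
(x,t)=\Bigl(\frac{j-\rho i}{\sigma N^{2/3}},\ \frac iN\Bigr),
\]
and give a path $\pi$ from $(i,j)$ to $(i',j')$ the weight
\[
w^N(\pi)=\frac{w(\pi)-\mu_1(i'-i)-\mu_2(j'-j)}{\chi N^{1/3}}.
\]
This is again a passage system, and it satisfies (C2). Write $d^N_k$ for the passage values of the $k$th copy. Functions of sites are extended to the plane by rounding to a nearest site. We shall use two hypotheses.
\begin{enumerate}
\item[(A)] $d^N_1$ converges in law to the directed landscape, uniformly on compact subsets of $\R^4_\uparrow$.
\item[(B)] For every $k$, the sequence $n^{-1/3}\bigl(G_k(n,\lfloor\rho n\rfloor)-(\mu_1+\rho\mu_2)n\bigr)$ is tight.
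\end{enumerate}

\begin{theorem}\label{thm:general}
Assume \textup{(A)}. Let $f^N_1\geq f^N_2\geq\cdots$ be deterministic sources on the row $i=0$ which converge in hypograph to initial data $f$. Suppose that for every compact $K\subset\HH^\circ$ and every $c\in\R$,
\begin{equation}\label{eq:loc}
\lim_{M\to\infty}\limsup_{N\to\infty}\Prob\Bigl[\sup_{|x|\geq M,\ q\in K}[f^N_1(x)+d^N_1(x,0;q)]>c\Bigr]=0.
\end{equation}
Suppose also that either \textup{(B)} holds, or each $f_k$ is finite and continuous and $f^N_k\to f_k$ locally uniformly.

Put $h^N_0=+\infty$ and $h^N_k=\Refl(f^N_k,h^N_{k-1})$ in the $k$th rescaled system. Then $(d^N_k,h^N_k)_{k\geq1}$ converges in law to $(\LL_k,h^f_k)_{k\geq1}$, uniformly on compact subsets of $\R^4_\uparrow$ and $\HH^\circ$ respectively.
\end{theorem}

Condition~\eqref{eq:loc} concerns the first layer only. It is automatic if the sources are $-\infty$ outside a fixed bounded set.

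\begin{proof}
Assume first (B). For each $k$ choose a countable set $D_k$ such that the points $(x,f_k(x))$, $x\in D_k$, are dense in the finite part of the graph of $f_k$. For $x\in D_k$ choose sites $o_N\to(x,0)$ with $f^N_k(o_N)\to f_k(x)$. For $m\geq1$ put $n=\lfloor N/m\rfloor$, and let $p_{N,m}$ be the site obtained from $o_N$ by adding $(n,\lfloor\rho n\rfloor)$ before rescaling. Then $p_{N,m}\to(x,1/m)$.

Lower each of the first $k$ sources to the value $f^N_k(o_N)$ at $o_N$ and to $-\infty$ elsewhere. By monotonicity of $\Refl$,
\begin{equation}\label{eq:early}
h^N_k(p_{N,m})\geq f^N_k(o_N)+Z^N_{k,x,m},
\end{equation}
where $Z^N_{k,x,m}$ is the value at $p_{N,m}$ of the $k$th layer grown from sources equal to zero at $o_N$. The sources of Proposition~\ref{prop:exact} differ from zero at the origin by at most $G_1(0,0)$. So translation invariance and (B) show that the limit laws of $m^{1/3}Z^N_{k,x,m}$, as $N\to\infty$, form a tight family in $m$.

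Fix compact sets $K_l$ whose interiors exhaust $\HH^\circ$. Let $Y^N_{k,l,M}$ be the supremum in~\eqref{eq:loc} formed with $f^N_k$, $d^N_k$ and $K_l$. We regard the $Y^N$ and $Z^N$ as variables in $[-\infty,\infty]$. Every subsequence then has a further subsequence along which the countable family $(d^N_k,Y^N_{k,l,M},Z^N_{k,x,m})$ converges in law. By Skorokhod's representation theorem we may assume that it converges almost surely, say to $(\LL_k,Y_{k,l,M},Z_{k,x,m})$. The $\LL_k$ are independent landscapes, and (C1) holds for every $k$.

We check the hypotheses of Proposition~\ref{prop:stability}. Condition (b) is given. The variables $Y_{k,l,M}$ decrease in $M$. By~\eqref{eq:loc} and $f^N_k\leq f^N_1$ they tend to $-\infty$ in probability, hence almost surely. This is (c). As $m\to\infty$ we have $Z_{k,x,m}\to0$ in probability, hence almost surely along a subsequence. With~\eqref{eq:early} this gives (d) for $x\in D_k$, and then for all $x$ by density. Condition (a) is trivial for $k=1$, and for $k\geq2$ it is the conclusion for $k-1$. By induction, $h^N_k\to h^f_k$ locally uniformly on $\HH^\circ$, almost surely. The limit law does not depend on the subsequence.

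In the continuous case only the proof of (d) changes. We show by induction on $k$ that
\begin{equation}\label{eq:flat}
\liminf h^N_k(q_N)\geq f_k(x)\qquad\text{whenever }q_N\in\HH\text{ and }q_N\to(x,0).
\end{equation}
Take $o_N\to(x,-1)$ and a geodesic of the $k$th system from $o_N$ to $q_N$. Let $\gamma_N$ be its part from its first visit to the row $i=0$ onwards. By Lemma~\ref{lem:usc}, $\gamma_N$ shrinks to the point $(x,0)$. By (C1), the weight $w^N(\gamma_N^r)=d^N_k(o_N;q_N)-d^N_k(o_N;r)$ then tends to zero uniformly in $r\in\gamma_N$. The convergence of $f^N_k$, the induction hypothesis and $f_{k-1}\geq f_k$ give $\liminf V(\gamma_N)\geq f_k(x)$. This proves~\eqref{eq:flat}. It follows that, for large $N$, we have $h^N_k\geq f_k(x)-\eta$ on a fixed neighbourhood of $(x,0)$ in $\HH$. This implies (d).
\end{proof}

\subsection{The solvable models}\label{sec:together}
We apply Theorem~\ref{thm:general} with every $f^N_k$ equal to the narrow wedge. The centring is linear in the site, so it passes through the definition of $\Refl$. By Proposition~\ref{prop:exact}, the functions $h^N_k$ of that theorem are therefore
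\[
\frac{G_k(i,j)-\mu_1i-\mu_2j}{\chi N^{1/3}},
\]
up to a uniform error of at most $G_1(0,0)/(\chi N^{1/3})$. It remains to verify (A) and (B).

\begin{proof}[Proof of Theorem~\ref{thm:warren}]
Take $\rho=\mu_1=\mu_2=\chi=1$ and $\sigma=2$. After Brownian scaling, (A) is~\cite[Theorem 1.5]{DOV22}. By Warren's theorem, $G_k(n,n)$ is distributed as the $k$th largest eigenvalue of a GUE matrix of size $n+k$ with entries of variance $n$. So $n^{-1/3}(G_k(n,n)-2n)$ converges in law~\cite{TW94}, which gives (B). Finally, $\lambda^{(n)}_k=G_k(n-k,\cdot)$. The shift by $k$ and the rounding change the rescaled site and the rescaled centring by $o(1)$. They do not affect locally uniform convergence to a continuous limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
For exponential and geometric weights and every $\rho>0$, Dauvergne and Vir\'ag~\cite{DV21} prove (A) with suitable constants.

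For (B), put $\nu^{(m)}_k(n)=G_k(m-k,n-k)$ when $m,n\geq k$, and $\nu^{(m)}_k(n)=0$ otherwise. After relabelling the weights, \eqref{eq:lattice} becomes
\[
\nu^{(m)}_k(n)=\min\Bigl\{\nu^{(m-1)}_{k-1}(n-1),\ w^{(m)}_k(n)+\max\bigl(\nu^{(m-1)}_k(n),\nu^{(m)}_k(n-1)\bigr)\Bigr\}.
\]
For geometric weights this is the dynamics with geometric jumps of Warren and Windridge~\cite{WW09}, started from zero. They show that level $m$ evolves as $m$ geometric random walks conditioned not to collide. In particular $\nu^{(m)}(n)$ has the law of the RSK shape of an $m\times n$ matrix of such weights, the Meixner ensemble. Letting the geometric parameter tend to $1$ and rescaling gives the same statement for exponential weights, with the Laguerre ensemble. In both ensembles the $k$th largest part, centred and scaled like the largest, converges in law to the $k$th point of the Airy point process as $m,n\to\infty$ with $n/m\to\rho$; see~\cite{Jo00,DNV23}. This gives (B).
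\end{proof}

\section{Long and short times}\label{sec:times}

\begin{proof}[Proof of Theorem~\ref{thm:process}(iii)]
Apply Proposition~\ref{prop:stability} inductively in $k$, with every system in the sequence equal to that of $\LL_k$. Condition (b) is given, and (c) follows from (L2) and the common growth bound. For (d), take $x_N\to x$ with $f^N_k(x_N)\to f_k(x)$. The constants in~\eqref{eq:ceiling} do not depend on the initial data, so
\[
h^{f^N}_k(x_N,\varepsilon)\geq f^N_k(x_N)-C\varepsilon^{1/4},\qquad 0<\varepsilon\leq1,
\]
with $C$ independent of $N$. Take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
The profile $f_1$ is bounded above, so $S_bf_k(x)=b^{-1}f_k(b^2x)\leq C/b$. If $x_b\to x\neq0$, the decay assumption gives $S_bf_k(x_b)\to-\infty$. If $f_k(z)>-\infty$, then $S_bf_k(b^{-2}z)\to0$. Thus each $S_bf_k$ converges in hypograph to the narrow wedge. The first statement follows from Theorem~\ref{thm:process}(iii) and the scaling property.

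The Airy line ensemble has the required decay by Corollary~\ref{cor:airy} and (L2). It is the state of~\eqref{eq:maxmin} at time $1$, so it satisfies the identity in law by the Markov and scaling properties. Conversely, suppose that $f$ satisfies the identity. The same two properties show, by induction on $n$, that $f$ has the law of
\[
b^{-n}h^f(b^{2n}\,\cdot\,,b^{3n}-1)=(S_{b^n}h^f)(\,\cdot\,,1-b^{-3n}).
\]
Apply the first statement conditionally on $f$. The right side then converges in law to $(h_k(\cdot,1))_{k\geq1}$, which is the Airy line ensemble.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:short}]
Consider the first $n$ lines and write $\A_k=h_k(\cdot,1)$. These curves are strictly ordered and independent of the landscapes after time $1$. Fix $\eta\in(0,1)$. By Theorem~\ref{thm:process}(ii) and~\eqref{eq:growth}, almost surely for all small $\delta$ and all $k\leq n$,
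\begin{equation}\label{eq:short}
h_k(0,1+\delta)-h_k(0,1)=\max_{|x|\leq\eta}\bigl[\A_k(x)-\A_k(0)+\LL_k(x,1;0,1+\delta)\bigr].
\end{equation}
By the Brownian Gibbs property~\cite{CH14}, the law of $(\A_k-\A_k(0))_{k\leq n}$ on $[-1,1]$ has a density with respect to that of $n$ independent two-sided Brownian motions $B_k$ of variance $2$. The density of its restriction to $[-\eta,\eta]$ tends to $1$ in $L^1$ as $\eta\downarrow0$, by backward martingale convergence and Blumenthal's zero-one law. So we may replace $\A_k-\A_k(0)$ by $B_k$ on the right of~\eqref{eq:short}. The cost in total variation tends to zero with $\eta$, uniformly in $\delta$.

After this replacement, scaling shows that the right sides divided by $\delta^{1/3}$ are independent copies of
\[
\max_{|x|\leq\eta\delta^{-2/3}}[B(x)+\LL_1(x,0;0,1)].
\]
Let $\delta\downarrow0$ and then $\eta\downarrow0$.
\end{proof}

\end{document}
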